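\documentclass[12pt,twoside]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customtheorem}[1]{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem{innercustomcor}{Corollary}
\newenvironment{customcorollary}[1]{\renewcommand\theinnercustomcor{#1}\innercustomcor}{\endinnercustomcor}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ZZ}{\widehat{\mathbb Z}}
\newcommand{\G}{\Gamma}
\newcommand{\kG}{\check\Gamma}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\hp}{\widehat{\pi}_1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
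\newcommand{\bG}{\mathbb G}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cor}{cor}

\begin{document}

\title{Torsion in procongruence mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the congruence completion of the mapping class group of a hyperbolic surface of finite type is virtually torsion-free in every genus. In fact, its level $m$ subgroup is torsion-free for all $m\geq3$. We also show that an element of prime order acts on homology like a periodic mapping class and, if the surface has punctures, is conjugate to one in the outer automorphism group of the profinite fundamental group.
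\bigskip

\noindent {\bf AMS Math Classification:} 57K20, 20E18, 14G32.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Torsion in the congruence completion}
Let $S$ be a connected oriented surface of finite type, without boundary and with $\chi(S)<0$. Its mapping class group $\G(S)$ embeds in the profinite group $\Out(\hp(S))$ (cf.\ \cite{Grossman}). The closure of the image is the \emph{procongruence mapping class group} $\kG(S)$, a quotient of the profinite completion $\hG(S)$. For $m\geq 3$, put
\[
\kG(S)[m]=\ker\bigl(\kG(S)\to\GL(H_1(S,\Z/m))\bigr).
\]
This is the closure of the level $m$ subgroup of $\G(S)$, which is torsion-free by Serre's lemma \cite{Serre}. The problem we address is whether $\kG(S)[m]$, or indeed any open subgroup of $\kG(S)$, is torsion-free as well.

For arithmetic groups the answer is negative: every open subgroup of $\Sp_{2g}(\ZZ)$ contains involutions. Because of such torsion, a higher rank arithmetic group with the congruence subgroup property cannot be good in the sense of Serre (cf.\ \cite[Introduction]{BZ}). For mapping class groups, both the congruence subgroup property $\hG(S)=\kG(S)$ (cf.\ \cite{Ivanov}) and goodness have been conjectured. Together they would give $\kG(S)[m]$ finite cohomological dimension, and hence no torsion.

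Both properties hold in genus at most $2$ (cf.\ \cite{DDH,Asada,hyp} and \cite{BZ}). In this range, profinite torsion was studied by Collas \cite{Collas}, Collas and Maugeais \cite{CM}, and Boggi and Zalesskii \cite{BZ}. Boggi \cite[Theorem~C]{Sym} showed that, in these genera, all finite solvable subgroups of $\hG(S)$ come from $\G(S)$. In genus at least $3$, both conjectures are open (cf.\ \cite{Wilton} and \cite[Question~9.6]{DGS} for the first). To our knowledge, it was not even known there whether finitely many primes occur as orders of elements of $\kG(S)$. We solve the problem in all genera, without assuming either conjecture.

\begin{customtheorem}{A}
For every connected oriented hyperbolic surface $S$ of finite type and every $m\geq3$, the profinite group $\kG(S)[m]$ is torsion-free.
\end{customtheorem}

\begin{customcorollary}{B}
Every finite subgroup of $\kG(S)$ embeds in $\GL(H_1(S,\Z/3))$. If $S$ is closed of genus $g$, the epimorphisms from $\kG(S)$ and from $\hG(S)$ to $\Sp_{2g}(\ZZ)$ do not split over any open subgroup.
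\end{customcorollary}

\subsection{Nielsen realization for elements of prime order}
The proof of Theorem~A gives a Lefschetz formula, independent of $\ell$, for the action of an element of prime order on $\ell$-adic homology. It also determines the associated extension of $\hp(S)$ in many cases.

\begin{customtheorem}{C}
Let $\sigma\in\kG(S)$ have prime order $p$. There is a mapping class $f\in\G(S)$ of order $p$ with the following properties.
\begin{enumerate}
\item For every prime $\ell$, the elements $\sigma$ and $f$ are conjugate in $\GL(H_1(S,\Q_\ell))$.
\item If $S$ is not closed, or if $H_1(S,\Q_\ell)^\sigma=0$ for some $\ell$, then $\sigma$ and $f$ are conjugate in $\Out(\hp(S))$.
\end{enumerate}
In particular, the same primes occur as orders of elements in $\G(S)$ and in $\kG(S)$.
\end{customtheorem}

We do not prove that $\sigma$ and $f$ are conjugate in $\kG(S)$ itself.

\subsection{The method and its sources}
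The starting point is an idea of Boggi \cite[Lemma~3.1]{Sym}. He compares a surface carrying a symmetry of prime order with the surface from which the fixed points have been removed. The two procongruence mapping class groups differ by a profinite braid group, on which the symmetry acts. This action is controlled by cohomology, through the results of \cite{BZ}, which rest on the localization theorems of Brown \cite{Brown} and Scheiderer \cite{Scheiderer}.

In \cite{Sym} the symmetry is a diffeomorphism, so that goodness of the braid group applies. Our $\sigma$ is only a limit of mapping classes, and we compute the relevant cohomology directly. This lets us remove the ``fixed points'' of $\sigma$, insert a free orbit, and move the orbit along any path. Moving the orbit proves that the fundamental group of the quotient is a free profinite group, and this is what links the prime $p$ to the other primes.

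The cohomology computation is a profinite form of those of Arnold \cite{Arnold} and Xicot\'encatl \cite{Xico}. Cyclic permutations of $p$ points are used in a similar way in theorems of Borsuk--Ulam type (cf.\ \cite{CL}). Changing a monodromy by moving branch points goes back to Clebsch and Hurwitz.

\subsection*{Use of generative AI}
This paper was written by an AI system.

\section{Preliminary results}
Throughout, $p$ is a prime and cohomology has coefficients in $\F_p$ unless others are given. We write $C(Z,M)$ for the locally constant functions from $Z$ to $M$, and $\amalg$ for the free profinite product. Generated subgroups are understood to be closed.

\subsection{Birman sequences and extensions}\label{birmansec}
Put $K=K(S)=\hp(S)$. This group is torsion-free and centerfree, and a loop $z$ about a puncture generates its own centralizer, which is isomorphic to $\ZZ$ (cf.\ \cite[Section~1]{Moc}). Let $A$ be the preimage of $\kG(S)$ in $\Aut(K)$. We identify $K$ with the subgroup of inner automorphisms.

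For a finite set $Y\subset S$, let $\kG(S\ssm Y;Y)$ be the open subgroup of $\kG(S\ssm Y)$ preserving $Y$. Let $\widehat B_Y(S)$ be the profinite completion of the braid group of $S$ based at $Y$. The Birman sequence
\begin{equation}\label{birman}
1\to\widehat B_Y(S)\to\kG(S\ssm Y;Y)\to\kG(S)\to1
\end{equation}
is exact (cf.\ \cite{Asada,HM}, \cite[Corollary~4.7 and Proposition~4.9]{CongTop} and \cite[Section~3.1]{Sym}). For a single point $x$, it identifies $\kG(S\ssm\{x\};\{x\})$ with $A$. The Fadell--Neuwirth sequences of pure braid groups of $S$ also stay exact after profinite completion, as their kernels have centerfree completions (cf.\ \cite{Anderson}).

For $\sigma\in\kG(S)$ of order $p$, let $\Delta(\sigma)$ be the preimage of $\la\sigma\ra$ in $A$:
\[
1\to K\to\Delta(\sigma)\xrightarrow{\ \psi\ }\Z/p\to1,
\]
where $\psi$ takes the value $1$ on the lifts of $\sigma$. For a periodic mapping class, this is the profinite fundamental group of the quotient orbifold.

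If $t\in\kG(S\ssm Y;Y)$ is a lift of $\sigma$ of order $p$, filling in $Y$ gives an epimorphism $\Delta(t)\to\Delta(\sigma)$. Its kernel is
\[
J_Y=\ker\bigl(K(S\ssm Y)\to K\bigr).
\]
If $\sigma$ fixes a puncture with loop $z$, it preserves the conjugacy class of $z$. The centralizer $D_z$ of $z$ in $\Delta(\sigma)$ is then a central extension of $\Z/p$ by $\la z\ra$, and so is abelian.

\begin{lemma}\label{filling}
Let $Y$ be nonempty and let $c_y$ be a loop about $y\in Y$. Then $\cd_pJ_Y\leq1$, and evaluation on the conjugates of the $c_y$ gives an isomorphism
\[
H^1(J_Y)\cong\bigoplus_{y\in Y}C(K,\F_p).
\]
\end{lemma}
\begin{proof}
The first claim holds because $K(S\ssm Y)$ is free. For an open normal subgroup $U$ of $K$, let $S_U\to S$ be the corresponding cover and $Y_U$ the preimage of $Y$. There is an exact sequence
\[
0\to H^1(S_U)\to H^1(S_U\ssm Y_U)\to\bigoplus_{y\in Y}C(K/U,\F_p)\to H^2(S_U).
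\]
In the direct limit over $U$, the two outer terms vanish and the second term becomes $H^1(J_Y)$.
\end{proof}

\begin{lemma}\label{counting}
Let $F$ be a finitely generated profinite group and $d$ a real number. If $|\Hom(F,Q)|=|Q|^d$ for every finite group $Q$, then $F$ is free profinite of rank $d$.
\end{lemma}
\begin{proof}
The case $Q=\Z/2$ shows that $d$ is an integer $\geq0$. By induction on $|Q|$, the group $F$ has as many epimorphisms to $Q$ as the free profinite group of rank $d$. The two groups thus have the same finite quotients, and so are isomorphic (cf.\ \cite[Section~3.2]{RZ}).
\end{proof}

\subsection{Centralizers and cohomology}
We need the following case of \cite[Corollary~12.19]{Scheiderer} (cf.\ also \cite[Theorem~3.2]{BZ}).

\begin{theorem}[Scheiderer]\label{localization}
Let $E$ be a profinite group with an open normal subgroup $N$ of index $p$ such that $\cd_pN<\infty$. For $n>\cd_pN$, the restriction map
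\[
H^n(E)\to\prod_T H^n\bigl(T\times Z_N(T)\bigr)
\]
is injective and has dense image. Here $T$ runs over representatives of the conjugacy classes of subgroups of order $p$ of $E$, and $Z_N(T)$ is the centralizer of $T$ in $N$.
\end{theorem}

All the factors on the right are nonzero. So $E$ contains an element of order $p$ if $H^n(E)\neq0$ for some $n>\cd_pN$. If this group has dimension one, all subgroups of order $p$ are conjugate.

\begin{lemma}\label{freemodule}
Let $T\cong\Z/p$ act on a free profinite group $F$ of finite rank and fix $z\in F$. If the evaluation map $\mathrm{ev}_z\colon H^1(F)\to\F_p$ is nonzero, it does not factor equivariantly through a free $\F_p[T]$-module.
\end{lemma}
\begin{proof}
Let $H=Z_F(T)$ and $n\geq2$. The Hochschild--Serre spectral sequences of $F\rtimes T$ and $H\times T$ have two rows, and give a commutative square
\[
\begin{array}{ccc}
H^n(F\rtimes T)&\longrightarrow&H^{n-1}(T,H^1(F))\\
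\downarrow&&\downarrow\\
H^n(H\times T)&\longrightarrow&H^{n-1}(T,H^1(H)).
\end{array}
\]
The left map is onto by Theorem~\ref{localization}, and the bottom map is onto by the K\"unneth formula. Hence the right map is onto. Since $z\in H$, evaluation at $z$ is a split epimorphism of trivial $T$-modules $H^1(H)\to\F_p$. Therefore $\mathrm{ev}_z$ induces a surjection $H^{n-1}(T,H^1(F))\to H^{n-1}(T)\neq0$. A free module has no cohomology in positive degrees.
\end{proof}

\subsection{Braids with trivial strands}\label{strands}
Let $Y=\{y_1,\dots,y_p\}$ lie in a disc $D\subset S$, which we use as a base point. Put $\cG=\kG(S\ssm Y;Y)$ and let $\Pi\subset\cG$ be the profinite pure braid group. Forgetting all points but one, in each of the $p$ possible ways, defines a continuous homomorphism
\[
\cG\to A^p\rtimes\mathfrak S_p .
\]
It maps $\Pi$ onto $K^p$. By~\eqref{birman}, its kernel is $N=\ker(\Pi\to K^p)$.

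Let $\cD\subset\cG$ be the closure of the group of mapping classes preserving $D$. Its image is $A\times\mathfrak S_p$, with $A$ embedded diagonally. In particular, $\cG=\Pi\cD$. So the profinite $\cG$-set $Z=\cG/\cD N$ identifies with the space $K^p/K$ of cosets of the diagonal.

Let $PB_p$ be the discrete pure braid group of $D$ and $\Lambda=H^{p-1}(PB_p)$. The group $\cG$ acts on $\Lambda$ through $\mathfrak S_p$. Let $\omega_{ij}\in H^1(PB_p)$ be the linking numbers. By \cite{Arnold}, the products $\prod_{j=2}^p\omega_{i(j)j}$ with $i(j)<j$ form a basis of $\Lambda$. Thus $\dim\Lambda=(p-1)!$.

\begin{lemma}\label{cohomN}
We have $\cd_pN\leq p-1$. Moreover:
\begin{enumerate}
\item $H^q(N)$ is a direct sum of subspaces indexed by the partitions of $Y$ into $p-q$ blocks, and $\cG$ permutes these subspaces as it permutes the partitions.
\item There is an isomorphism of $\cG$-modules $H^{p-1}(N)\cong C(Z,\Lambda)$.
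\end{enumerate}
\end{lemma}
\begin{proof}
For a nonempty subset $B\subseteq Y$, define $N_B$ in the same way as $N=N_Y$. Write $N_{ij}$ when $B=\{y_i,y_j\}$. If $B=B'\sqcup\{y_j\}$ with $B'$ nonempty, the Fadell--Neuwirth sequence restricts to an exact sequence
\[
1\to J_{B'}\to N_B\to N_{B'}\to1.
\]
This gives the bound on $\cd_pN$, and shows that $N_{ij}=J_{\{y_i\}}$. By Lemma~\ref{filling}, the maps $N_B\to N_{ij}$, for $y_i\in B'$, induce an isomorphism $\bigoplus_iH^1(N_{ij})\cong H^1(J_{B'})$. In particular, every class on $J_{B'}$ extends to $N_B$. By the Leray--Hirsch theorem and induction, cup product gives an isomorphism
\begin{equation}\label{forests}
H^q(N)\cong\bigoplus_{i}\ \bigotimes_{j\in I}H^1(N_{i(j)j}).
\end{equation}
The sum is over the functions $i\colon I\to\{1,\dots,p\}$ with $I\subseteq\{2,\dots,p\}$, $|I|=q$ and $i(j)<j$.

(i) Joining each $j\in I$ to $i(j)$ gives a forest, whose components partition $Y$ into $p-q$ blocks. Apply~\eqref{forests} to each $N_B$ as well. We see that the summands with a given partition span the image of $\bigotimes_BH^{|B|-1}(N_B)$ in $H^q(N)$, where $B$ runs over the blocks. An element $g\in\cG$ conjugates the kernel of $N\to N_B$ to that of $N\to N_{gB}$. So it permutes these images as claimed.

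(ii) Let $\res\colon H^{p-1}(N)\to\Lambda$ be induced by $PB_p\to N$. It commutes with the mapping classes preserving $D$ and hence, by continuity, with $\cD N$. So we get a map of $\cG$-modules
\[
\rho\colon H^{p-1}(N)\to C(Z,\Lambda),\qquad \rho(u)(g\cD N)=g\cdot\res(g^{-1}u).
\]
The same construction for two points gives a map $H^1(N_{ij})\to C(K^2/K,\F_p)$, $\varphi\mapsto\tilde\varphi$. This is the isomorphism of Lemma~\ref{filling}. For $g=(g_1,\dots,g_p)\in K^p$, we have
\[
\rho\Bigl(\prod_{j=2}^p\varphi_j\Bigr)(g)=\prod_{j=2}^p\tilde\varphi_j(g_{i(j)},g_j)\cdot\prod_{j=2}^p\omega_{i(j)j},
\qquad\varphi_j\in H^1(N_{i(j)j}).
\]
When $q=p-1$, the forest of $i$ is a tree. Hence $g\mapsto(g_{i(j)}g_j^{-1})_j$ is a homeomorphism $Z\to K^{p-1}$. It follows that $\rho$ maps the summand of~\eqref{forests} indexed by $i$ isomorphically onto $C(Z,\F_p)\cdot\prod_j\omega_{i(j)j}$. So $\rho$ is bijective.
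\end{proof}

\section{Orbits and fixed points of an element of prime order}
In this section, $\sigma\in\kG(S)$ has order $p$.

\subsection{Inserting a free orbit}
We keep the notation of Section~\ref{strands}. Let $\tau\in\mathfrak S_p$ be the cycle $i\mapsto i+1$. For any lift $\delta\in A$ of $\sigma$, the element $(\delta,\dots,\delta,\delta^{1-p})\tau$ belongs to $\cG/N$ and has order $p$. So $\cG/N$ always contains elements of order $p$ lying over $(\sigma,\tau)$.

\begin{proposition}\label{orbit}
Let $\bar s\in\cG/N$ be an element of order $p$ lying over $(\sigma,\tau)$.
\begin{enumerate}
\item If $\Delta(\sigma)$ is torsion-free, then $\bar s$ has a lift of order $p$ to $\cG$, and any two such lifts are conjugate under $N$.
\item If $\bar s=(\alpha,\dots,\alpha)\tau$ with $\alpha\in\Delta(\sigma)$ of order $p$, then $\bar s$ has a lift of order $p$ to $\cG$.
\end{enumerate}
\end{proposition}
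\begin{proof}
Let $E\subset\cG$ be the preimage of $T=\la\bar s\ra$, and consider the spectral sequence
\[
E_2^{i,q}=H^i(T,H^q(N))\Rightarrow H^{i+q}(E).
\]
Since $p$ is prime, $\tau$ preserves no partition of $Y$ other than the two trivial ones. By Lemma~\ref{cohomN}(i), the module $H^q(N)$ is induced from the trivial group for $0<q<p-1$. For $i>0$, only the rows $q=0$ and $q=p-1$ can thus be nonzero.

(i) If $\bar s$ fixed a point of $Z$, it would be conjugate under $K^p$ to an element $(\alpha,\dots,\alpha)\tau$ of the image of $\cD$. Then $\alpha$ would be a lift of $\sigma$ with $\alpha^p=1$, contrary to the hypothesis. So $T$ acts freely on $Z$. This action has a clopen fundamental domain, and $C(Z,\Lambda)$ is an induced module as well.

It follows that $H^n(E)\cong H^n(T)$ has dimension one for $n>p$. By Theorem~\ref{localization}, the group $E$ has exactly one conjugacy class of subgroups of order $p$. Each of them contains a unique lift of $\bar s$ and, together with $N$, generates $E$. This proves (i).

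(ii) Choose $k\in K$ with $\alpha(k)\neq k$. The element $(k,\alpha(k),\dots,\alpha^{p-1}(k))\in K^p$ commutes with $\bar s$ and is not diagonal. Its coset and the trivial coset are two distinct fixed points of $T$ in $Z$. Take disjoint invariant clopen neighborhoods of them. The functions that are constant on each neighborhood and zero elsewhere form a copy of $\Lambda\oplus\Lambda$ in $C(Z,\Lambda)$. Evaluation at the two points shows that it is a direct summand as a $T$-module.

Since $p$ does not divide $\dim\Lambda$, the $\F_p[T]$-module $\Lambda$ is not free, and $H^i(T,\Lambda)\neq0$ for all $i>0$. Hence $\dim E_2^{i,p-1}\geq2$. The only differential that can affect this term goes to $H^{i+p}(T)$, which has dimension one. So $H^n(E)\neq0$ for all $n\geq p$, and Theorem~\ref{localization} gives the required lift.
\end{proof}

\subsection{Rigidity at a puncture}
A nontrivial periodic diffeomorphism cannot fix a boundary circle pointwise. The next result is the procongruence version of this fact.

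\begin{proposition}\label{rigidity}
If $\sigma$ fixes a puncture with loop $z$, then $D_z$ is torsion-free, and hence isomorphic to $\ZZ$.
\end{proposition}
\begin{proof}
Otherwise $D_z$ contains a lift $\alpha$ of $\sigma$ of order $p$. By Proposition~\ref{orbit}(ii), there is a lift $t\in\kG(S\ssm Y;Y)$ of $\sigma$ which has order $p$ and permutes $Y$ cyclically. Let $z'\in K(S\ssm Y)$ be a loop about the same puncture which maps to $z$. Filling in $Y$ maps the centralizer of $z'$ in $\Delta(t)$ isomorphically onto $D_z$, since it is an isomorphism on $\la z'\ra$ and on the quotient $\Z/p$. So $t$ is represented by an automorphism $\alpha'$ of $K(S\ssm Y)$ which has order $p$ and fixes $z'$.

Now fill in all punctures of $S$ except the given one. We obtain a free profinite quotient $F$ of $K(S\ssm Y)$ on which $T=\la\alpha'\ra$ acts. It is the profinite fundamental group of a surface with $p+1$ punctures. Evaluation on the loops about the points of $Y$ is therefore an epimorphism from $H^1(F)$ onto the free $\F_p[T]$-module $\F_p^Y$. Evaluation at $z'$ is minus the sum of the coordinates of this map. This contradicts Lemma~\ref{freemodule}.
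\end{proof}

\subsection{Removing the fixed points}
For a prime $\ell$, define the Lefschetz number of $\sigma$ by
\[
L_\ell(\sigma)=\sum_i(-1)^i\operatorname{tr}\bigl(\sigma\mid H_i(S,\Z_\ell)\bigr),
\]
where $\sigma$ acts trivially on $H_0$ and $H_2$.

\begin{proposition}\label{removal}
There are a finite set $R\subset S$ and a lift $\sigma^\circ\in\kG(S\ssm R;R)$ of $\sigma$ of order $p$ such that $S^\circ=S\ssm R$ is not closed, $\Delta(\sigma^\circ)$ is torsion-free, and one of the following holds.
\begin{enumerate}
\item $\sigma^\circ$ fixes every point of $R$.
\item $S$ is closed and $R$ is a single orbit with $p$ points.
\end{enumerate}
If $r$ is the number of points of $R$ fixed by $\sigma^\circ$, then $L_\ell(\sigma^i)=L_\ell((\sigma^\circ)^i)+r$ for all $\ell$ and $0<i<p$.
\end{proposition}
\begin{proof}
Suppose that $\Delta=\Delta(\sigma)$ has torsion. Then $\sigma$ has a lift $\delta\in A=\kG(S\ssm\{x\};\{x\})$ of order $p$. Put $\Delta'=\Delta(\delta)$, so that there is an exact sequence
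\[
1\to J_{\{x\}}\to\Delta'\to\Delta\to1.
\]
We claim that $\dim H^2(\Delta')=\dim H^2(\Delta)-1$.

Let $c$ be a loop about $x$ and $D_c$ its centralizer in $\Delta'$. The image $T$ of $D_c$ in $\Delta$ has order $p$ and is a complement to $K$. By Lemma~\ref{filling}, evaluation on the conjugates of $c$ identifies the $\Delta$-module $H^1(J_{\{x\}})$ with $C(\Delta/T,\F_p)$. By Shapiro's lemma, the Hochschild--Serre spectral sequence becomes a long exact sequence
\begin{equation}\label{gysin}
\cdots\to H^{n-2}(T)\to H^n(\Delta)\to H^n(\Delta')\to H^{n-1}(T)\to H^{n+1}(\Delta)\to\cdots.
\end{equation}
The constant function $1$ transgresses to a class $e\in H^2(\Delta)$ which vanishes on $\Delta'$. Up to sign, the restriction of $e$ to $T$ is the class of the extension $D_c/\la c^p\ra$. By Proposition~\ref{rigidity}, this group is cyclic of order $p^2$. So $e$ restricts to a generator of $H^2(T)$.

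For $n\geq2$, multiply $e$ by the pullback under $\psi$ of a generator of $H^{n-2}(\Z/p)$. The product is nonzero on $T$ and vanishes on $\Delta'$. Hence all the maps $H^{n-2}(T)\to H^n(\Delta)$ in~\eqref{gysin} are nonzero, and therefore injective. The cases $n=2$ and $n=3$ give the claim.

As $H^2(\Delta)$ is finite, we can repeat this step only finitely many times. We end with a set $R$ as in (i) for which $\Delta(\sigma^\circ)$ is torsion-free. The surface $S\ssm R$ is closed only if $S$ is closed and $\Delta(\sigma)$ was torsion-free from the start. In that case, Proposition~\ref{orbit}(i) gives a lift as in (ii). The group $\Delta(\sigma^\circ)$ is then torsion-free, being an extension of $\Delta(\sigma)$ by $J_R$.

Finally, the homology sequence of the pair $(S,S^\circ)$ is equivariant, and $H_2(S,S^\circ;\Z_\ell)$ is the permutation module on $R$. This gives the formula for the Lefschetz numbers.
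\end{proof}

\section{Proof of Theorem~A}
The main step is the following result.

\begin{theorem}\label{free}
Suppose that $S$ is not closed, that $\sigma\in\kG(S)$ has order $p$, and that $P=\Delta(\sigma)$ is torsion-free. Then $P$ is a free profinite group of rank $1-\chi(S)/p$.
\end{theorem}

We keep these hypotheses in Sections~\ref{boundary} and~\ref{moving}. To each puncture of $S$, with loop $z$, we attach a \emph{peripheral element} $b\in P$. If $\sigma$ does not fix the puncture, put $b=z$. Otherwise, let $b$ be the generator of $D_z\cong\ZZ$ with $b^p=z$. The conjugacy class of $b$ in $P$ depends only on the orbit of the puncture, and $\psi(b)\neq0$ exactly when the puncture is fixed.

\subsection{Surfaces with boundary}\label{boundary}
Write $S$ as the union of a compact surface $\Sigma$ and a collar $\partial\Sigma\times[0,1)$. Let $V$ consist of $p$ equally spaced points on each boundary circle, and let $\bG$ be the profinite fundamental groupoid of $\Sigma$ based at $V$.

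Let $\G(\Sigma,V)$ be the group of isotopy classes of orientation-preserving diffeomorphisms of $\Sigma$ which preserve $V$ and are isometries on $\partial\Sigma$. We extend them to the collar as products. Let $\kG(\Sigma,V)$ be the closure of the image of this group in $\Aut(\bG)$. It maps onto $\kG(S)$.

\begin{lemma}\label{boundarylift}
The element $\sigma$ has a lift of order $p$ to $\kG(\Sigma,V)$, and this lift acts freely on $V$.
\end{lemma}
\begin{proof}
For a boundary circle $a$, let $t_a$ be the twist by one $p$-th of a turn along $a$. For $v\in V$, let $z_v$ be the boundary loop at $v$. We first check that the kernel $M$ of $\kG(\Sigma,V)\to\kG(S)$ is the free $\ZZ$-module on the $t_a$.

An element of $M$ preserves each boundary circle. After multiplication by twists, it fixes $V$ and the boundary arcs. On the vertex group at $v$ it is then an inner automorphism fixing $z_v$. So it is conjugation by a power of $z_v$, which we cancel by a further twist. Now it multiplies a path from $v$ to a point $w$ of another circle by an element centralizing $z_w$. We cancel this by a twist along that circle. Thus the $t_a$ generate $M$. They are independent because, for $v\in a$, the element $t_a^p$ acts on the vertex group at $v$ as conjugation by $z_v^{\pm1}$, while the other twists act trivially on it.

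Let $\tilde\sigma$ be any lift of $\sigma$. Then $\tilde\sigma^p$ is an invariant element of the permutation module $M$. If $\sigma$ preserves $a$, then $\tilde\sigma$ rotates the $p$ points of $V\cap a$, so that $\tilde\sigma^p$ fixes them. The coefficient of $t_a$ in $\tilde\sigma^p$ is therefore divisible by $p$. Hence $\tilde\sigma^p$ is a norm, and some element of $M\tilde\sigma$ has order $p$. If that element fixed a point of $V$, its action on the vertex group would be an element of order $p$ of $P$.
\end{proof}

From now on, $\sigma$ also denotes this lift. For $v\in V$, put $y_v=(v,1/2)$, a point of the collar. For $W\subseteq V$, the profinite fundamental groupoid of $S\ssm\{y_w:w\in W\}$ based at $V$ is obtained from $\bG$ by freely adjoining a loop $c_w$ about $y_w$ at each $w\in W$. A class $f\in\G(\Sigma,V)$ maps this groupoid to the one for $fW$. It acts as $f$ on $\bG$ and sends $c_w$ to $c_{fw}$. This action extends continuously to $\kG(\Sigma,V)$.

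Taking for $W$ the orbit of $v$, we obtain a lift of $\sigma$ of order $p$:
\[
\sigma_v\in\kG(S\ssm Y_v;Y_v),\qquad Y_v=\{y_v,y_{\sigma v},\dots,y_{\sigma^{p-1}v}\}.
\]
The group $P_v=\Delta(\sigma_v)$ is torsion-free, so that it also has peripheral elements.

\begin{lemma}\label{freeproduct}
We have $P_v=P\amalg\la c\ra$, where $c=c_v$, and filling in $Y_v$ is the projection killing $c$. Orient the loops $c_w$ suitably. For the orbit of punctures of $S$ whose collars contain $Y_v$, the peripheral element of $P_v$ is conjugate to $bc$, where $b$ is a peripheral element of $P$ for that orbit. For the other punctures of $S$, the peripheral elements of $P_v$ are conjugate to those of $P$.
\end{lemma}
\begin{proof}
The vertex group at $v$ of the groupoid $\bG\rtimes\la\sigma\ra$ is an extension of $\la\sigma\ra$ by $K$ with the given outer action. So it is $P$. The same description applies to $P_v$, with the loops $c_{\sigma^iv}$ adjoined to $\bG$. Since $\sigma$ permutes these loops freely, the second semidirect product is obtained from the first by freely adjoining the single loop $c_v$. This gives the free product decomposition.

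If $\sigma$ moves the boundary circle through $v$, then $b=z_v$. Otherwise $b$ is given by the arc from $v$ to the next point of $V$, together with the power of $\sigma$ that relates its two ends. In both cases, the peripheral element of $P_v$ is obtained by pushing this path outward across one point of $Y_v$, which multiplies it by $c$. The other collars contain no point of $Y_v$.
\end{proof}

\subsection{Moving an orbit}\label{moving}
We identify all the groups $P_v$ with $P\amalg\la c\ra$, using paths between the base points. For a character $a$ of $P$ with values in $\Z_p$ or $\F_p$, let $(a,j)$ be the character of $P\amalg\la c\ra$ which extends $a$ and sends $c$ to $j$.

For a path $\gamma$ in $\Sigma$ with endpoints in $V$, let $\gamma^\vee\in H^1(K,\Z_p)$ be the intersection number with $\gamma$. By Lefschetz duality, these classes generate $H^1(K,\Z_p)$.

\begin{lemma}\label{push}
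For every path $\gamma$ in $\Sigma$ from $v\in V$ to $w\in V$, there is an isomorphism $\theta_\gamma\colon P_v\to P_w$ with the following properties.
\begin{enumerate}
\item It preserves the conjugacy class of $c$, and that of the peripheral element of each orbit of punctures of $S$.
\item We have $(a,1)\circ\theta_\gamma=(a\pm\cor(\gamma^\vee),1)$, where $\cor$ is the corestriction from $K$ to $P$ and the sign is independent of $\gamma$ and $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
We regard profinite braids from $Y_v$ to $Y_w$ as outer isomorphisms from $K(S\ssm Y_v)$ to $K(S\ssm Y_w)$, as we may by~\eqref{birman}. Since $\Pi\to K^p$ is onto, there is such a braid $\beta_0$ whose strand starting at $y_{\sigma^iv}$ is the profinite path $\sigma^i(\gamma)$, for every $i$.

Conjugating a braid by $f\in\G(\Sigma,V)$ replaces its strands by their images under $f$. By continuity, this also holds for profinite braids and for $f\in\kG(\Sigma,V)$. Hence $\sigma_w\beta_0\sigma_v^{-1}$ has the same strands as $\beta_0$. In other words, the elements $\beta_0\sigma_v\beta_0^{-1}$ and $\sigma_w$ of $\kG(S\ssm Y_w;Y_w)$ are congruent modulo $N$. Both have order $p$, so they are conjugate under $N$ by Proposition~\ref{orbit}(i). We obtain a braid $\beta$ with the same strands as $\beta_0$ such that
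\[
\beta\sigma_v\beta^{-1}=\sigma_w .
\]
Conjugation by a representative of $\beta$ is an isomorphism $\theta_\gamma\colon P_v\to P_w$.

A braid preserves the conjugacy class of the loop about each puncture of $S$, and sends loops about $Y_v$ to conjugates of loops about $Y_w$. Since $p$-th roots in the groups $D_z$ are unique, this gives (i).

A braid becomes trivial when its points are filled in. So $\theta_\gamma$ induces an inner automorphism of $P$, and $(a,0)\circ\theta_\gamma=(a,0)$. By (i), the $\Z_p$-valued character $(0,1)\circ\theta_\gamma$ has the form $(a_\gamma,1)$. It remains to compute $a_\gamma$.

On $K(S\ssm Y_w)$, the character $(0,1)$ vanishes on $K=\hp(\Sigma)$ and takes the value $1$ on every $c_{\sigma^iw}$. Up to sign, it is the intersection number with the $p$ vertical rays in the collar that go from $Y_w$ to the punctures of $S$. A discrete braid pulls each ray back to an arc that is homotopic in $S$ to the corresponding strand followed by the ray. So the pullback of $(0,1)$ restricts on $\Sigma$ to plus or minus the sum of the intersection numbers with the strands. By continuity, the same holds for $\beta$. As $\sigma$ preserves intersection numbers, we get
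\[
a_\gamma|_K=\pm\sum_{i=0}^{p-1}\sigma^i(\gamma^\vee)=\pm\cor(\gamma^\vee)|_K .
\]
A $\Z_p$-valued character of $P$ is determined by its restriction to $K$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{free}]
Since $P$ is torsion-free, Serre's theorem \cite{Serrecd} gives $\cd_pP=\cd_pK=1$. Hence $\cor\colon H^1(K)\to H^1(P)$ is onto. The character $\psi$ is thus, modulo $p$, an integral combination of the classes $\cor(\gamma^\vee)$. Composing the corresponding maps $\theta_\gamma^{\pm1}$, we obtain an automorphism $\theta$ of $P\amalg\la c\ra$ such that
\[
(0,1)\circ\theta=(\psi,1)
\]
as characters with values in $\F_p$. The kernels of $(0,1)$ and $(\psi,1)$ are therefore isomorphic.

Write $\widehat F_n$ for the free profinite group of rank $n$. By the Kurosh theorem for open subgroups (cf.\ \cite[Section~9.1]{RZ}),
\[
\ker(0,1)\cong\underbrace{P\amalg\dots\amalg P}_{p}\amalg\widehat F_1,
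\qquad
\ker(\psi,1)\cong K\amalg\widehat F_p .
\]
The group $K$ is free of rank $1-\chi(S)$. Counting homomorphisms to a finite group $Q$ gives
\[
|\Hom(P,Q)|^p\,|Q|=|Q|^{1-\chi(S)+p}.
\]
So $|\Hom(P,Q)|=|Q|^{1-\chi(S)/p}$, and Lemma~\ref{counting} applies.
\end{proof}

\subsection{Conclusion of the proof}
We return to an arbitrary $S$ and an arbitrary $\sigma\in\kG(S)$ of order $p$. Take $S^\circ$, $\sigma^\circ$ and $r$ as in Proposition~\ref{removal}. By Theorem~\ref{free}, the group $\Delta(\sigma^\circ)$ is free of rank $d=1-\chi(S^\circ)/p$. It has a basis on which $\psi$ takes the values $1,0,\dots,0$. The Schreier basis of the kernel then gives
\[
H_1(S^\circ,\Z_\ell)\cong\Z_\ell\oplus\Z_\ell[\Z/p]^{d-1}.
\]
So the nontrivial powers of $\sigma^\circ$ have Lefschetz number zero, and
\begin{equation}\label{lefschetz}
L_\ell(\sigma^i)=r\geq0\qquad\text{for every prime $\ell$ and }0<i<p.
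\end{equation}

If $\kG(S)[m]$ had torsion, it would contain an element $\sigma$ of prime order. Let $\ell$ be an odd prime dividing $m$ or, if there is none, let $\ell=2$. In the second case $4$ divides $m$. By Minkowski's lemma, $\sigma$ acts trivially on $H_1(S,\Z_\ell)$. Then $L_\ell(\sigma)=\chi(S)<0$, which contradicts~\eqref{lefschetz}. This proves Theorem~A.

The first assertion of Corollary~B is the case $m=3$. For the second, note that, for all large primes $\ell$, a given open subgroup of $\Sp_{2g}(\ZZ)$ contains the involution which is $-1$ at $\ell$ and $1$ at all other primes. A section with values in $\kG(S)$ would send it to an involution in $\kG(S)[3]$. A section with values in $\hG(S)$ would give one with values in $\kG(S)$.

\section{Nielsen realization}
Let $\sigma\in\kG(S)$ have order $p$, and keep $S^\circ$, $\sigma^\circ$, $R$, $r$ and $d$ as above. Put $P=\Delta(\sigma^\circ)$. Let $b_1,\dots,b_n\in P$ be peripheral elements, one for each orbit of punctures of $S^\circ$. For a tuple $e=(e_2,\dots,e_n)$ of integers $\geq0$, let $P(e)$ be the quotient of $P$ by the normal closure of $b_2^{e_2},\dots,b_n^{e_n}$. Put $P_1=P(1,\dots,1)$.

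\begin{lemma}\label{splitting}
The group $P_1$ is free of rank $d-n+1$, and
\[
P(e)\cong P_1\amalg\la x_2\ra\amalg\dots\amalg\la x_n\ra,\qquad\la x_j\ra\cong\ZZ/e_j\ZZ .
\]
Under this isomorphism, $b_j$ is conjugate to $x_j$ for $j\geq2$, and $b_1$ is conjugate to $u\,x_2^{-1}\cdots x_n^{-1}$ for some $u\in P_1$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{push} to $S^\circ$ and to a path from a point $v$ near the first orbit to a point $w$ near the $j$-th, where $j\geq2$. Then kill the $j$-th peripheral element on both sides. By Lemma~\ref{freeproduct}, for suitable representatives of the $b_i$, this element is $b_j$ in $P_v$ and $b_jc$ in $P_w$. We obtain an isomorphism
\[
\bigl(P/\la\!\la b_j\ra\!\ra\bigr)\amalg\la c\ra\xrightarrow{\ \sim\ }\bigl(P\amalg\la c\ra\bigr)/\la\!\la b_jc\ra\!\ra=P .
\]
Up to conjugacy, it sends $c$ to $b_j^{-1}$, $b_1c$ to $b_1$, and $b_i$ to $b_i$ for $i\neq1,j$.

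Put $x_j=c^{-1}$ and pass to quotients. We get $P(e)\cong P(e')\amalg\la x_j\ra$, where $e'$ is $e$ with $e_j$ replaced by $1$. Applying this for $j=n,\dots,2$ in turn gives the decomposition. The formula for $b_1$ follows as well, because at each step we may change the decomposition of $P(e')$ by an inner automorphism.

For $e=(0,\dots,0)$, we find $P\cong P_1\amalg\widehat F_{n-1}$. Since $P$ is free of rank $d$, Lemma~\ref{counting} shows that $P_1$ is free of rank $d-n+1$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
(i) Let $\overline S$ be the closed surface obtained by filling in all punctures of $S^\circ$. The invariant part of $H_1(S^\circ,\Q_\ell)$ has dimension $d$. Its subspace spanned by loops about punctures has dimension $n-1$. The quotient is the invariant part of $H_1(\overline S,\Q_\ell)$, which is symplectic and so has even dimension $2h$. Thus $d=2h+n-1$.

The loops about all the punctures of $S^\circ$ have sum zero in homology. Hence $p\sum_jb_j=0$ in the abelianization of $P$. This group is torsion-free, so that $\sum_j\psi(b_j)=0$.

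Let $X$ be a surface of genus $h$ with $n$ punctures. By the last relation, there is a homomorphism $\pi_1(X)\to\Z/p$ which sends the loop about the $j$-th puncture to $\psi(b_j)$. We may choose it surjective unless $h=0$ and all the $\psi(b_j)$ vanish. That case cannot occur, since it would give
\[
\chi(\overline S)=\chi(S^\circ)+pn=p(1-d)+pn=2p>2 .
\]

The resulting cyclic cover of $X$ has the same Euler characteristic and the same number of punctures as $S^\circ$. So it is homeomorphic to $S^\circ$. Its deck group permutes the punctures in the same way as $\la\sigma^\circ\ra$. Filling in those that correspond to $R$, we obtain a mapping class $f\in\G(S)$ of order $p$ with $r$ fixed points. By the Lefschetz formula and~\eqref{lefschetz}, all powers of $f$ and $\sigma$ have the same traces on $H_1(S,\Q_\ell)$. This proves (i).

(ii) An isomorphism $\Delta(\sigma)\to\Delta(f)$ compatible with the maps to $\Z/p$ restricts to an automorphism of $K$ which conjugates $\sigma$ to $f$. So it is enough to construct such an isomorphism. When $\sigma^\circ$ fixes $R$ pointwise, $\Delta(\sigma)$ is the quotient of $P$ by the normal closure of the $p$-th powers of the peripheral elements at $R$.

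Suppose first that $S$ is not closed. Number the orbits so that the first consists of punctures of $S$. Lemma~\ref{splitting} gives
\[
\Delta(\sigma)\cong\widehat F_{d-r}\amalg\underbrace{\Z/p\amalg\dots\amalg\Z/p}_{r}.
\]
As $K$ is torsion-free, $\psi$ is nonzero on each finite factor, and we choose a generator of the factor on which it takes the value $1$. If $r>0$, we multiply the free generators by powers of one of these, so that $\psi$ vanishes on them. If $r=0$, we choose a basis on which $\psi$ takes the values $1,0,\dots,0$. Thus the pair $(\Delta(\sigma),\psi)$ depends, up to isomorphism, only on $p$, $r$ and $\chi(S)$. The same argument applies to $f$, which has the same $r$ by~\eqref{lefschetz}. So the two pairs are isomorphic.

Finally, suppose that $S$ is closed and $H_1(S,\Q_\ell)^\sigma=0$, that is, $h=0$. We saw that some $\psi(b_j)$ is then nonzero. So we are in case (i) of Proposition~\ref{removal}, with $n=r$ and $d=r-1$. By Lemma~\ref{splitting}, the group $P_1$ is trivial. Hence $P$ is the profinite fundamental group of a sphere with $r$ punctures, with loops about them conjugate to $b_1,\dots,b_r$. It follows that $\Delta(\sigma)$ is the profinite completion of the Fuchsian group of signature $(0;p,\dots,p)$ with $r$ cone points. The restriction of $\psi$ to this Fuchsian group defines a cyclic cover of the kind used in (i). Taking for $f$ the deck transformation corresponding to $1\in\Z/p$, we obtain $\Delta(f)\cong\Delta(\sigma)$ over $\Z/p$.
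\end{proof}

\begin{thebibliography}{99}
\bibitem{Anderson} M.~P.~Anderson, \emph{Exactness properties of profinite completion functors}, Topology \textbf{13} (1974), 229--239.
\bibitem{Arnold} V.~I.~Arnold, \emph{The cohomology ring of the colored braid group}, Math. Notes \textbf{5} (1969), 138--140.
\bibitem{Asada} M.~Asada, \emph{The faithfulness of the monodromy representations associated with certain families of algebraic curves}, J. Pure Appl. Algebra \textbf{159} (2001), 123--147.
\bibitem{hyp} M.~Boggi, \emph{The congruence subgroup property for the hyperelliptic modular group: the open surface case}, Hiroshima Math. J. \textbf{39} (2009), 351--362.
\bibitem{CongTop} M.~Boggi, \emph{Congruence topologies on the mapping class group}, J. Algebra \textbf{546} (2020), 518--552.
\bibitem{Sym} M.~Boggi, \emph{A congruence subgroup property for symmetric mapping class groups}, arXiv:2408.12486.
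\bibitem{BZ} M.~Boggi, P.~Zalesskii, \emph{Finite subgroups of the profinite completion of good groups}, arXiv:2406.08639.
\bibitem{Brown} K.~S.~Brown, \emph{Cohomology of groups}, Graduate Texts in Math. 87, Springer, 1982.
\bibitem{CL} F.~Cohen, E.~L.~Lusk, \emph{Configuration-like spaces and the Borsuk--Ulam theorem}, Proc. Amer. Math. Soc. \textbf{56} (1976), 313--317.
\bibitem{Collas} B.~Collas, \emph{Action of the Grothendieck--Teichm\"uller group on torsion elements of full Teichm\"uller modular groups in genus zero}, J. Th\'eor. Nombres Bordeaux \textbf{24} (2012), 605--622.
\bibitem{CM} B.~Collas, S.~Maugeais, \emph{Composantes irr\'eductibles de lieux sp\'eciaux d'espaces de modules de courbes, action galoisienne en genre quelconque}, arXiv:1403.2517.
\bibitem{DGS} R.~Detcherry, P.~Godfard, R.~Santharoubane, \emph{On the density and surjectivity of $\mathrm{SO}(3)$-Witten--Reshetikhin--Turaev quantum representations}, arXiv:2607.09633.
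\bibitem{DDH} S.~Diaz, R.~Donagi, D.~Harbater, \emph{Every curve is a Hurwitz space}, Duke Math. J. \textbf{59} (1989), 737--746.
\bibitem{Grossman} E.~K.~Grossman, \emph{On the residual finiteness of certain mapping class groups}, J. London Math. Soc. (2) \textbf{9} (1974), 160--164.
\bibitem{HM} Y.~Hoshi, S.~Mochizuki, \emph{On the combinatorial anabelian geometry of nodally nondegenerate outer representations}, Hiroshima Math. J. \textbf{41} (2011), 275--342.
\bibitem{Ivanov} N.~V.~Ivanov, \emph{Fifteen problems about the mapping class groups}, Proc. Sympos. Pure Math. 74, Amer. Math. Soc., 2006, 71--80.
\bibitem{Moc} S.~Mochizuki, \emph{A combinatorial version of the Grothendieck conjecture}, Tohoku Math. J. \textbf{59} (2007), 455--479.
\bibitem{RZ} L.~Ribes, P.~Zalesskii, \emph{Profinite groups}, second edition, Springer, 2010.
\bibitem{Scheiderer} C.~Scheiderer, \emph{Real and \'etale cohomology}, Lecture Notes in Math. 1588, Springer, 1994.
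\bibitem{Serre} J.-P.~Serre, \emph{Rigidit\'e du foncteur de Jacobi d'\'echelon $n\geq3$}, appendix to Expos\'e 17, S\'eminaire Henri Cartan \textbf{13} (1960/61).
\bibitem{Serrecd} J.-P.~Serre, \emph{Sur la dimension cohomologique des groupes profinis}, Topology \textbf{3} (1965), 413--420.
\bibitem{Wilton} H.~Wilton, \emph{The congruence subgroup property for mapping class groups and the residual finiteness of hyperbolic groups}, with an appendix by A.~Sisto, arXiv:2410.00556.
\bibitem{Xico} M.~A.~Xicot\'encatl, \emph{Orbit configuration spaces, infinitesimal braid relations in homology and equivariant loop spaces}, Ph.D. thesis, University of Rochester, 1997.
\end{thebibliography}

\end{document}
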